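\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\GL}{GL}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Ycal}{\mathcal{Y}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Mcal}{\mathcal{M}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}
\title{Generic and superdecomposable modules over tame algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a finite dimensional algebra with $n$ simple modules over an algebraically closed field. A non-zero module is {\em superdecomposable} if it has no indecomposable direct summand. We show that if $A$ is not domestic, then $A$ has a superdecomposable pure-injective module, and the transfinite radical of its module category is non-zero. This proves, for all algebras, the existence half of Prest's conjecture on superdecomposable modules. We also show that if $A$ is domestic, then it has at most $n$ generic modules, and that this bound is sharp. Both results come from a study of the maps between homogeneous tubes.
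\end{abstract}

\maketitle

The infinite dimensional modules over a tame hereditary algebra have a structure theory resembling that of modules over a Dedekind domain \cite{R1}. The description of the Baer and the Mittag-Leffler modules by Angeleri H\"ugel, Herbera and Trlifaj \cite{AHT} is a good example. Behind this theory lies a short list of pure-injective modules: the finite dimensional ones, the Pr\"ufer modules, the adic modules, and one generic module. Every pure-injective module is the pure-injective hull of a direct sum of modules from this list.

For which algebras can there be a theory of this kind? The basic obstruction is a superdecomposable pure-injective module, since no list of indecomposable modules accounts for it. Prest conjectured that such a module exists if and only if the algebra is not domestic, see \cite{P1,P2}. Existence is known, at least over countable fields, for wild algebras \cite{GP,Pa}, non-domestic string algebras \cite{Pu}, tubular algebras \cite{HP}, strongly simply connected algebras of non-polynomial growth \cite{KP}, and some skew-gentle and Jacobian algebras \cite{Sa}. In the tame cases, the proofs use an explicit description of modules. A parallel question concerns the radical of the module category. Kerner and Skowro\'nski \cite{KS} studied algebras whose infinite radical is nilpotent, and Schr\"oer \cite{Sc} proved that a special biserial algebra is domestic if and only if its transfinite radical vanishes.

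We prove that every non-domestic algebra has a superdecomposable pure-injective module and a non-zero transfinite radical (Theorem \ref{main}). We also prove that there is a gap: a tame algebra with $n$ simple modules has either at most $n$ generic modules, or infinitely many. No classification of algebras or of modules is used. We do not prove the converse half of Prest's conjecture, namely that domestic algebras have no superdecomposable pure-injective modules.

\medskip

Section 1 recalls the one-parameter families of a tame algebra. In Section 2 we consider coherent functors that are invariant under the Auslander--Reiten translation. Such a functor is {\em large} if it is non-zero on a whole family. We show that a large invariant functor always has a subquotient that is the direct sum of two large invariant functors (Proposition \ref{split}). So a single such functor produces all the phenomena above (Theorem \ref{wide}).

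In Sections 3 and 4 we assume that there is no large invariant functor. Then each family has a simple submodule that is killed by all maps to the other families (Lemma \ref{exposed}). The main step is to show that two families cannot share this simple module (Theorem \ref{bound}). For string algebras the reason is that two bands with a common socle vertex can be concatenated. In general, the concatenation is replaced by a divisor in a variety of modules, along which a canonical idempotent has a pole. Section 5 collects the results and removes the countability assumption from Ziegler's existence criterion in our situation.

\bigskip

Throughout, $k$ is an algebraically closed field, and $A$ is a basic finite dimensional $k$-algebra with radical $J$ and with $n$ simple modules. Modules are finite dimensional right modules, except when they are called generic or pure-injective. We write $\hom=\dim_k\Hom_A$, and $D$, $\tau$, $\nu$ for the duality, the Auslander--Reiten translation and the Nakayama functor. ``Almost all'' means all but finitely many, and a ``general'' point is one in a suitable dense open set.

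We use the Auslander--Reiten formula $\Ext^1(X,Y)\cong D\overline{\Hom}(Y,\tau X)$ and the Harada--Sai lemma, see \cite{ARS}. A projective presentation $p\colon P_1\to P_0$ of $X$ gives an exact sequence
\begin{equation}\label{four}
0\to\Hom(X,Y)\to\Hom(P_0,Y)\to\Hom(P_1,Y)\to D\Hom(Y,\Ker\nu p)\to0 .
\end{equation}
If $p$ is minimal, then $\Ker\nu p=\tau X$. With $g_X=[P_0]-[P_1]$ we then have
\begin{equation}\label{euler}
\hom(X,Y)-\hom(Y,\tau X)=\hom(g_X,Y).
\end{equation}

Let $\rad$ be the radical of mod-$A$. Its transfinite powers are defined by taking intersections at limit ordinals $\lambda$, and by $\rad^{\lambda+i}=(\rad^\lambda)^{i+1}$. Their intersection $\rad^\infty$ is the {\em transfinite radical}.

Let $\Ccal$ be the category of {\em coherent}, that is, finitely presented, functors from mod-$A$ to vector spaces. Put $\Ccal_0=0$, let $\Ccal_{\alpha+1}$ consist of the functors having a finite filtration with uniserial factors in $\Ccal/\Ccal_\alpha$, and take unions at limit ordinals. We say that $A$ {\em has width} if this chain exhausts $\Ccal$. This is the functorial form of Ziegler's condition on the lattice of pp-formulas \cite[\S7.3, \S13.2]{P1}. A countable ring without width has a superdecomposable pure-injective module \cite[7.8]{Z}.

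\bigskip

\section{One-parameter families}

{\em In Sections 1--4 we assume that $A$ is tame.}

A module is {\em generic} if it is indecomposable, of infinite dimension, and of finite length over its endomorphism ring. We need the following results of Crawley-Boevey \cite[\S5]{CB1}. For each generic module $G$ there are a cofinite set $C_G\subseteq k$ and a bimodule $\Mcal_G$, free of finite rank over $k[C_G]$, with $\Mcal_G\otimes k(t)\cong G$. The modules $G_\sigma[r]=\Mcal_G\otimes k[t]/(t-\sigma)^r$, $\sigma\in C_G$, have these properties.

\begin{enumerate}
\item[(F1)] For fixed $\sigma$ they form a homogeneous tube, whose almost split sequences are induced from those of $k[t]$. Different $\sigma$ give different tubes.
\item[(F2)] For each $d$, almost all indecomposable modules of dimension $d$ have the form $G_\sigma[r]$, and only finitely many $G$ are involved.
\item[(F3)] $A$ is domestic if and only if it has only finitely many generic modules.
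\end{enumerate}

We call $G$ a {\em family}, and the modules $G_\sigma=G_\sigma[1]$ its {\em members}. We may always remove finitely many points from $C_G$. For a coherent functor $F$, the number $\dim F(G_\sigma)$ equals $\dim_{k(t)}F(G)$ for almost all $\sigma$. These numbers determine $G$, so two different families share only finitely many members.

\begin{lem}\label{torsion}
Let $P_1\to P_0$ be a projective presentation of a module $X$, and let $G$ be a family.
\begin{enumerate}
\item The torsion at $\sigma$ of the cokernel of $\Hom(P_0,\Mcal_G)\to\Hom(P_1,\Mcal_G)$ has one cyclic summand of length $r$ for each direct summand $G_\sigma[r]$ of $X$, and no other summands. In particular, the spaces $\Hom(X,G_\sigma)$ form a vector bundle over the set of those $\sigma$ whose tube contains no summand of $X$.
\item If $x\in X$ is killed by all maps $X\to G_\sigma$ for infinitely many $\sigma$, then the same holds for every $\sigma$ in this set. If moreover $X$ is a member of $G$, then $x$ is killed by $\rad\End X$.
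\end{enumerate}
The dual statements hold for $\Hom(G_\sigma,X)$.
\end{lem}

\begin{proof}
Let $h$ be the rank of $\Hom(X,\Mcal_G)$, and let $n_j$ be the lengths of the cyclic torsion summands at $\sigma$. Then $f(r)=\hom(X,G_\sigma[r])=rh+\sum_j\min(r,n_j)$. By (F1), the number $2f(r)-f(r-1)-f(r+1)$ is the multiplicity of $G_\sigma[r]$ in $X$. This proves (1).

In (2), the element $x$ is killed by $\Hom(X,\Mcal_G)$, and the first claim follows. If $X=G_s$, then the image of $\Hom(X,\Mcal_G)$ in $\End X$ is a hyperplane by (1). Its elements lift to $G_s[2]$, so it contains no automorphism. Hence it is the radical.
\end{proof}

Let $\Ycal$ be a finite set of families, and let $Y$ be a member of some family. Consider the members $Y'\not\cong Y$ of the families in $\Ycal$. We write $R(Y)=R^{\Ycal}(Y)$ for the intersection of the kernels of all maps $Y\to Y'$, and $U(Y)$ for the sum of the images of all maps $Y'\to Y$. By Lemma \ref{torsion}, it suffices to let $Y'$ run through infinitely many members of each family in $\Ycal$. For a module $T$, we write $R_T(X)$ for the intersection of the kernels of all maps $X\to T$.

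\begin{lem}\label{bundle}
Let $H$ be a family. Over a cofinite subset of $C_H$, the submodules $R(H_\sigma)$ and $U(H_\sigma)$ form subbundles of $\Mcal_H$. There is a finite direct sum $T$ of members of the families in $\Ycal$ with $R_T(H_\sigma)=R(H_\sigma)$ for almost all $\sigma$. Its summands can be chosen outside any given finite set.
\end{lem}

\begin{proof}
For each such sum $T$, the $R_T(H_\sigma)$ form a subbundle over a cofinite set. Choose $T$ so that its rank is minimal. Given a further member $Y'$, all maps $H_\sigma\to Y'$ kill this subbundle for almost all $\sigma$. By Lemma \ref{torsion} and continuity, they do so whenever $H_\sigma\not\cong Y'$. So the subbundle is $R(H_\sigma)$.

For one fixed $\sigma$ we can cut out $R(H_\sigma)$ by members outside a given finite set. By semicontinuity, the same members work for almost all $\sigma$. The claim on $U$ is dual.
\end{proof}

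\bigskip

\section{Invariant functors}

An indecomposable module is {\em non-stable} if its $\tau$-orbit contains a projective or an injective module. Let $\Ncal$ be the ideal of all maps factoring through a direct sum of non-stable modules. Put $\Scal=(\text{mod-}A)/\Ncal$. Then $\tau$ induces an autoequivalence of $\Scal$.

An {\em invariant functor} is a functor $F$ on $\Scal$, with an isomorphism $F\cong F\tau$, which as a functor on mod-$A$ embeds in a coherent functor. An {\em invariant subfunctor} is one that is preserved by this isomorphism. If $\tau X\cong X$, then the subfunctor $F_X$ generated by $F(X)$ is invariant and coherent.

A functor is {\em large} if it is coherent and non-zero on infinitely many indecomposable modules of the same dimension. For coherent $F$, this means that $F(G)\neq0$ for some generic module $G$. So the coherent functors that are not large form a Serre subcategory.

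A subfunctor of a coherent functor has an essential socle of finite length. If the functor is invariant, then its socle is supported on $\tau$-periodic modules. By \cite{HPR}, a component $\Gamma$ of the stable Auslander--Reiten quiver that contains a periodic module is finite or a stable tube. For $W$ in such a tube, let $\ell(W)$ be its quasi-length. Put $\ell(W)=0$ for all other $W$. We denote by $t_W(F)$ and $s_W(F)$ the multiplicities of the simple functor at $W$ in the top and in the socle of $F$.

\begin{lem}\label{tube}
Let $Q$ be a coherent invariant functor that is not large, and let $\Gamma$ be a stable component of periodic modules.
\begin{enumerate}
\item If $\Gamma$ is a tube, let $W_i$ be the direct sum of its modules of quasi-length $i$. Then $\dim Q(W_i)$ has a constant value $c_\Gamma(Q)$ for $i\gg0$, and
$$c_\Gamma(Q)\le\sum_{W\in\Gamma}\ell(W)\,\bigl(t_W(Q)+s_W(Q)\bigr).$$
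\item If $Q$ is non-zero on $\Gamma$ and has no top on $\Gamma$, then $\Gamma$ is a tube and $c_\Gamma(Q)\geq1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The Auslander--Reiten quiver is locally finite. So a non-stable neighbour of a periodic module has a finite $\tau$-orbit, and there are only finitely many such neighbours. Hence for $i\gg0$ we have direct sums of almost split sequences
$$0\to W_i\to W_{i+1}\oplus W_{i-1}\to W_i\to0 .$$
It follows that for each coherent $F$ the function $\dim F(W_i)$ is eventually linear in $i$. Its slope $\rho(F)$ is a non-negative integer, and $\rho$ is additive on exact sequences.

Thus $X\mapsto\rho(\Hom(X,-))$ is a character in the sense of \cite[\S5]{CB2}. By that paper, there are indecomposable endofinite modules $N_j$ such that $\rho(F)$ is the sum of the lengths of the $\End N_j$-modules $F(N_j)$. As $\rho$ vanishes on simple functors, all $N_j$ are generic. So $\rho(Q)=0$, and $\varphi(i)=\dim Q(W_i)$ is eventually constant.

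Apply $Q$ to an almost split sequence $W\to W'\to\tau^{-1}W$. The resulting complex has homology of dimension $s_W(Q)$ on the left and $t_{\tau^{-1}W}(Q)$ on the right. Since $Q$ vanishes on non-stable modules, we get
$$2\varphi(i)-\varphi(i-1)-\varphi(i+1)\le\sum_{W\in\Gamma,\ \ell(W)=i}\bigl(t_W(Q)+s_W(Q)\bigr),$$
where $\varphi(0)=0$. Multiply by $i$ and sum over $i\geq1$. The left hand side becomes $c_\Gamma(Q)$.

(2) Each element of $Q(W)$, $W\in\Gamma$, is a sum of images under arbitrarily long paths of irreducible maps in $\Gamma$. By the Harada--Sai lemma, the support of $Q$ in $\Gamma$ cannot be finite.
\end{proof}

For an invariant functor $F$, put $b(F)=\sum_W(\ell(W)+1)\,s_W(F)$.

\begin{lem}\label{generated}
Let $F$ be an invariant functor. There are at most $b(F)$ members $X$ of families such that $F(X)\ne0$ and $F_X$ is not large.
\end{lem}

\begin{proof}
At most $\sum_Ws_W(F)$ tubes meet the socle of $F$. Let $X_1,\dots,X_N$ be members as in the statement whose tubes $\Gamma_1,\dots,\Gamma_N$ do not meet it. Put $F_j=F_{X_j}$. For $i\ne j$, the functor $F_j$ has neither top nor socle on $\Gamma_i$. So it vanishes there by Lemma \ref{tube}.

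Consider $Q_j=(F_1+\dots+F_j)/(F_1+\dots+F_{j-1})$. It vanishes on $\Gamma_i$ for $i\neq j$, and it agrees with $F_j$ on $\Gamma_j$. Hence it is non-zero and has no socle on any $\Gamma_i$. So its socle meets a periodic component $\Gamma$ different from all $\Gamma_i$. Since the top of $Q_j$ lies at $X_j$, Lemma \ref{tube}(2) gives $c_\Gamma(Q_j)\geq1$. Summing over all tubes $\Gamma$ other than the $\Gamma_i$, we obtain
$$N\le\sum_\Gamma c_\Gamma(F_1+\dots+F_N)\le\sum_W\ell(W)\,s_W(F).\qedhere$$
\end{proof}

The duality $F\mapsto DFD$ yields a dual statement for a coherent invariant functor $F$. Let $F^X$ be the quotient of $F$ by its largest subfunctor vanishing on $X$. Then $F^X$ is large for almost all members $X$ with $F(X)\neq0$.

\begin{prop}\label{split}
Every large invariant functor $F$ has a subquotient $F'\oplus F''$ where $F'$ and $F''$ are large invariant functors.
\end{prop}

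\begin{proof}
Choose a family $G$ with $F(G_\lambda)\neq0$ for infinitely many $\lambda$, and write $F_\lambda=F_{G_\lambda}$. A chain $0\neq F_{\lambda_1}\subseteq\dots\subseteq F_{\lambda_N}$ with distinct $\lambda_i$ yields a non-zero composite $G_{\lambda_N}\to\dots\to G_{\lambda_1}$. So $N$ is bounded by the Harada--Sai lemma. By Ramsey's theorem, there is an infinite set $\Lambda$ such that the $F_\lambda$, $\lambda\in\Lambda$, are pairwise incomparable.

The functor $F/F_\mu$ is the cokernel of a map $\Hom(E_\mu,-)\to\Hom(X,-)$, where $X$ is fixed and $\dim E_\mu$ is bounded independently of $\mu$. It vanishes on injective modules, so $X\to E_\mu$ is a monomorphism. If $Y_\mu$ is its cokernel, then
$$F/F_\mu\subseteq\Ext^1(Y_\mu,-)\subseteq D\Hom(-,\tau Y_\mu).$$
By (F2), $\ell$ is bounded on modules of bounded dimension. So the numbers $b(F/F_\mu)$ have a common bound $b$.

By Lemma \ref{generated}, for each $\mu\in\Lambda$ the functor $(F_\lambda+F_\mu)/F_\mu$ is large for all but at most $b$ elements $\lambda\ne\mu$ of $\Lambda$. Among any $2b+2$ elements of $\Lambda$, there are therefore $\lambda\neq\mu$ for which this holds in both orders. The required subquotient is $(F_\lambda+F_\mu)/(F_\lambda\cap F_\mu)$.
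\end{proof}

\begin{thm}\label{wide}
Assume that there is a large invariant functor. Then $A$ is not domestic, $A$ does not have width, and $\rad^\infty\neq0$.
\end{thm}

\begin{proof}
By Proposition \ref{split}, a large invariant functor $F$ has subquotients that are direct sums of arbitrarily many large invariant functors. If there were only finitely many generic modules $G$, the number of summands would be bounded by $\sum_G\dim_{k(t)}F(G)$. So $A$ is not domestic.

Suppose that $A$ has width. Let $\alpha$ be minimal such that $\Ccal_{\alpha+1}$ contains a large invariant functor $F$. In $\Ccal/\Ccal_\alpha$ the summands above are non-zero. So their number is bounded by the length of a filtration of $F$ with uniserial factors, a contradiction.

Call a $\tau$-stable ideal $\mathfrak a$ of $\Scal$ {\em active} if $\mathfrak aF\neq0$ for every large invariant functor $F$. The radical of $\Scal$ is active, since a coherent semisimple functor has finite support. Given $F$, there are modules $X$ and $Y$ such that $F(X)$ generates $F$ and $Y$ supports its socle. The condition $\mathfrak aF\neq0$ then depends only on the finite dimensional space $\mathfrak a(X,Y)$. So the intersection of a descending chain of active ideals is active.

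Let $\mathfrak a$ and $\mathfrak b$ be active, and let $F$ be large and invariant. For infinitely many members $X$ the quotient $F^X$ is large. For these, $\mathfrak aF^X\neq0$, and hence $(\mathfrak aF)(X)\ne0$. By Lemma \ref{generated}, $\mathfrak aF$ contains a large invariant functor. Thus $\mathfrak b\mathfrak aF\neq0$, and $\mathfrak b\mathfrak a$ is active.

It follows that all transfinite powers of the radical of $\Scal$ are active. They are the images of the ideals $\rad^\alpha$, because Hom-spaces are finite dimensional. Hence $\rad^\infty\neq0$.
\end{proof}

\bigskip

\section{Exposed submodules}

{\em In Sections 3 and 4 we assume that there is no large invariant functor.} By Theorem \ref{wide}, this holds for every domestic algebra.

\begin{lem}\label{exposed}
\begin{enumerate}
\item If $\tau X\cong X$, then $\Scal(X,Y)=0=\Scal(Y,X)$ for almost all members $Y$ of families.
\item For each member $Y$ and each finite set $\Ycal$ of families, we have $R(Y)\neq0$ and $U(Y)\ne Y$.
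\end{enumerate}
\end{lem}

\begin{proof}
(1) Apply Lemma \ref{generated} to $D\Scal(-,X)\subseteq D\Hom(-,X)$, and dualize.

(2) Suppose that $R(Y)=0$. By (1) and Lemma \ref{torsion}, $Y$ embeds in a finite direct sum $Y_0$ of members with $\Scal(Y,Y_0)=0$. Put $H=\Hom(Y,Y_0)$ and $H'=(\rad\End Y_0)H$. Then $H'\neq H$.

Every map from $Y$ to an injective module extends to $Y_0$. So $H'$ contains all maps that factor through an injective module. Let $H_P\subseteq H$ consist of the maps that factor through a projective module. Since $\tau$ fixes $Y$ and $Y_0$, it induces an isomorphism $H/(H'+H_P)\to H/H'$. Hence $H_P\subseteq H'$, and $\tau$ acts bijectively on $H/H'$.

By induction on $j$, the space $H'$ now contains all maps factoring through $\tau^{-j}P$ or $\tau^jI$, with $P$ projective and $I$ injective. Thus $H=\Ncal(Y,Y_0)\subseteq H'$, a contradiction. The claim on $U(Y)$ is dual.
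\end{proof}

The next lemma is needed only for simple modules with self-extensions.

\begin{lem}\label{loop}
Let $Y$ be a member and $S$ a simple module. Let $L\subseteq Y$ be a direct sum of at least two copies of $S$ that is killed by $\rad\End Y$. Then each non-zero map $y\colon S\to L$ induces a non-zero map
$$\Ext^1(Y/L,S)\to\Ext^1(Y,Y).$$
\end{lem}

\begin{proof}
Identify $L$ with $\Hom(S,L)$. No non-zero map $S\to Y$ factors through an injective module. So the Auslander--Reiten formula gives $\Ext^1(Y,S)\cong D\Hom(S,Y)$. Write $\lambda_\zeta\in DL$ for the functional defined by $\zeta\in\Ext^1(Y,S)$. Every element of $DL$ arises in this way. Since $\rad\End Y$ kills $L$, the same formula shows that $y_*\zeta=\lambda_\zeta(y)\theta$ for $y\in L$, where $\theta$ is the class of an almost split sequence.

It therefore suffices to show that every $\zeta$ splits over $L$. Suppose that $\zeta\colon 0\to S\to\widehat Y\to Y\to0$ does not. Let $j$ be maximal with $L\subseteq YJ^j$, and put $L_1=L\cap YJ^{j+1}\neq L$. The preimage of $L$ in $\widehat Y$ is not semisimple and lies in $\widehat YJ^j+S$. So $S\subseteq\widehat YJ^{j+1}$.

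If $\lambda_\zeta(y)=0$, then $y$ extends to $\widehat Y$, and so $y\in L_1$. Hence $\Ker\lambda_\zeta=L_1$, and $L_1$ is a hyperplane in $L$. The classes that do not split over $L$ span $\Ext^1(Y,S)$. So every $\lambda_\zeta$ vanishes on $L_1$. This forces $L_1=0$ and $\dim L=1$, a contradiction.
\end{proof}

We now show that a direct sum of members cannot degenerate to modules from other families.

\begin{prop}\label{rigid}
Let $\Ycal$ be a finite set of families, and let $H$ be a family. There is a cofinite set $C\subseteq C_H$ with the following property.

Let $(X_y)$ be modules parametrized by an irreducible variety $Z$. Assume that the general $X_y$ is a direct sum of pairwise non-isomorphic members of families in $\Ycal$. Assume that $X=X_x$ is a direct sum of modules from pairwise different homogeneous tubes, among them $H_{t_1}[r_1],\dots,H_{t_l}[r_l]$ with $t_i\in C$. Then the general $X_y$ has at least $r_1+\dots+r_l$ summands $H_\sigma$ with $\sigma\in C$.
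\end{prop}

\begin{proof}
Take $C$ such that $R(H_\sigma)$ and $U(H_\sigma)$ are subbundles over $C$.

We first compare $X$ with a general $X_y$. Both are $\tau$-invariant, and they have the same dimension vector. Put
$$\delta(N)=\hom(N,X)-\hom(N,X_y),\qquad\delta'(N)=\hom(X,N)-\hom(X_y,N).$$
By \eqref{euler}, $\delta'(N)-\delta(N)=\hom(g_X-g_{X_y},N)$. For a simple module $S$, the function $\hom(-,S)-\dim\Ext^1(-,S)$ is lower semicontinuous. So all coefficients of $g_X-g_{X_y}$ are $\le0$. On the other hand, $\delta(A)=0$ and $\delta'(A)\geq0$. Hence $g_X=g_{X_y}$ and $\delta=\delta'$.

Formula \eqref{euler} for $N$ gives $\delta(N)=\delta'(\tau N)=\delta(\tau N)$. As $\delta$ vanishes on projective and on injective modules, it vanishes on every non-stable $N$. So for such $N$ the spaces $\Hom(X_y,N)$ form a vector bundle near $x$.

The rank of a map of bundles is lower semicontinuous. Hence, for a fixed module $Y$, we have $\dim\Ncal(X,Y)\le\hom(X_y,Y)$ for general $y$. By Lemma \ref{exposed}(1), $\Ncal(X,H_\sigma)=\Hom(X,H_\sigma)$ for almost all $\sigma$. So for almost all $\sigma$ the number $\hom(X,H_\sigma)$ equals the general value $h$ of $\hom(X_y,H_\sigma)$ on $Z\times C$.

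Extend a minimal presentation of $X$ to presentations $p_y\colon P_1\to P_0$ of $X_y$ for $y$ near $x$. Since $g_X=g_{X_y}$, we have $\Ker\nu p_y\cong\tau X_y\cong X_y$ for general $y$. Consider the map of bundles
$$\pi(y,\sigma)\colon\Hom(P_0,H_\sigma)\to\Hom(P_1,H_\sigma),$$
and let $h'$ be the general dimension of its cokernel. By \eqref{four}, the kernels of $\pi$ and of its transpose contain
$$\Hom(X_y,U(H_\sigma))\qquad\text{and}\qquad\Hom(H_\sigma/R(H_\sigma),\Ker\nu p_y),$$
respectively. At a general point these inclusions are equalities, by the definition of $U$ and $R$. So the two spaces have dimension at least $h$ and $h'$ everywhere.

At $(x,t_i)$ the two kernels have dimension $h+1$ and $h'+1$, by Lemma \ref{torsion}. They contain an epimorphism $X\to H_{t_i}$ and a monomorphism $H_{t_i}\to\tau X$. By Lemma \ref{exposed}(2), these maps do not lie in the two displayed spaces. Hence those spaces form subbundles of ranks $h$ and $h'$ near all the points $(x,t_i)$.

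After removing these subbundles, $\pi$ becomes a map between bundles of equal rank. By Lemma \ref{torsion}, its determinant vanishes on $\{x\}\times C$ to order $r_i$ at $t_i$. For general $y$ its zeros on $\{y\}\times C$ are simple, and each comes from a summand $H_\sigma$ of $X_y$. Near the points $(x,t_i)$, the zero scheme is flat and quasi-finite over $Z$. So its general fibre has length at least $\sum r_i$.
\end{proof}

\bigskip

\section{The number of families}

\begin{thm}\label{bound}
If there is no large invariant functor, then $A$ has at most $n$ generic modules.
\end{thm}

The proof occupies this section. Suppose that there are $n+1$ families. Apply Lemma \ref{exposed}(2) to this set of families. We find a simple module $S$ and two of the families, $G\neq G'$, such that $S$ embeds in $R(Y)$ for infinitely many members $Y$ of each. This remains true when we take $\Ycal=\{G,G'\}$, as we do from now on. In this section, ``member'' means a member of $G$ or $G'$ unless another family is named.

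Let $L(Y)$ be the sum of all submodules of $R(Y)$ isomorphic to $S$. We shrink $C_G$ and $C_{G'}$ so that $G$ and $G'$ share no member, and so that the $L(Y)$ form subbundles, of ranks $a\geq1$ and $a'\geq1$. By Lemma \ref{torsion}, every non-isomorphism between members kills $R(Y)$.

The quotients $G_\sigma/L(G_\sigma)$ have only finitely many indecomposable summands in total. Otherwise, by (F2), some $G_\sigma$ would map onto a member of a family of smaller dimension, contrary to Lemma \ref{exposed}(2). Isomorphism classes are constructible. So after shrinking, all these quotients are isomorphic to a single module $E$. In the same way, $G'_\sigma/L(G'_\sigma)\cong E'$. Put $M_1=E\oplus E'$ and $c=a+a'$. Shrinking once more, we assume that $\Hom(M_1,Y)$ and $\Ext^1(M_1,Y)$ form vector bundles as $Y$ runs through either family.

For a member $Y$ and a submodule $L'\subseteq L(Y)$, let $N(L')$ be the image of $\Ext^1(M_1,L')\to\Ext^1(M_1,Y)$.

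\begin{lem}\label{square}
We have $\dim N(L(Y))=c\dim L(Y)$. If $0\neq L'\subsetneq L(Y)$, then $\dim N(L')>c\dim L'$.
\end{lem}

\begin{proof}
Take members $Y_1$ of $G$ and $Y_2$ of $G'$. Put $X_1=Y_1\oplus Y_2$ and $K_1=L(Y_1)\oplus L(Y_2)\cong S^c$. The sequence $0\to K_1\to X_1\to M_1\to0$ gives an exact sequence
$$\Hom(X_1,Y)\to\Hom(K_1,Y)\xrightarrow{\ \partial\ }\Ext^1(M_1,Y)\to\Ext^1(X_1,Y),$$
and $\partial$ maps $\Hom(K_1,L')$ into $N(L')$.

First choose $Y_1,Y_2\not\cong Y$. Then $\partial$ is injective. All maps $Y\to\tau X_1\cong X_1$ kill $L(Y)$. By the Auslander--Reiten formula, $\Ext^1(X_1,L(Y))\to\Ext^1(X_1,Y)$ is zero. So every element of $N(L(Y))$ has the form $\partial f$. If $g\colon Y\to Y'$ is a map to a member $Y'\not\cong Y,Y_1,Y_2$, then $\partial(gf)=g_*\partial f=0$, and so $gf=0$. Thus $f(K_1)\subseteq L(Y)$. This proves the first claim.

Now choose one of the $Y_i$ equal to $Y$. Each map $X_1\to Y$ restricts on $K_1$ to a multiple of the projection onto $L(Y)$. So $\partial$ is injective on $\Hom(K_1,L')$. The image of $\partial$ dies in $\Ext^1(X_1,Y)$, whereas $N(L')$ does not, by Lemma \ref{loop}. This proves the second claim.
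\end{proof}

Put $m=c^2$, $M=M_1^m$, $K=S^{mc}$, and $V=\Ext^1(M,K)$. For $\xi\in V$, let $0\to K\to X_\xi\to M\to0$ be the corresponding extension. Call a module {\em standard} if it is a direct sum of $m$ distinct members of $G$ and $m$ distinct members of $G'$. Every standard module occurs as some $X_\xi$, with $K$ the sum of the submodules $L(Y)$.

By Lemma \ref{square}, for each member $Y$ the map
$$\Hom(K,L(Y))\to N(L(Y))^m,\qquad f\mapsto f_*\xi,$$
is a square matrix. Its determinant $\Delta(\xi,Y)$ is a regular function of $\xi$ and of the parameter of $Y$. It vanishes if and only if there is a map $f\colon X_\xi\to Y$ with $0\neq f(K)\subseteq L(Y)$. It is a determinantal semi-invariant of the kind introduced by Schofield \cite{S}. Let $V_Y\subseteq V$ be its zero set. For $\xi$ obtained from a standard module as above, $\xi\in V_Y$ if and only if $Y$ is a summand of $X_\xi$.

\begin{lem}\label{general}
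\begin{enumerate}
\item The $V_Y$ are pairwise different irreducible hypersurfaces.
\item For general $\xi$, the module $X_\xi$ is standard, and $K$ is the sum of the submodules $L(Y)$ of its summands.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By the preceding observation, the $V_Y$ are different non-empty hypersurfaces. Say $\dim L(Y)=a$. If $f\colon K\to L(Y)$ has image $L'$ of dimension $z$, then the equation $f_*\xi=0$ imposes $m\dim N(L')$ linear conditions on $\xi$. Up to scalars, the maps of rank $z$ form a variety of dimension $z(a-z)+mcz-1$.

By Lemma \ref{square}, for $z<a$ these maps account for a subset of $V$ of codimension at least $m-z(a-z)+1\geq2$. For $z=a$ they account for the image of a vector bundle over an irreducible variety. So $V_Y$ is irreducible.

(2) Let $\xi_0$ come from a standard module. The function $\Delta(\xi_0,-)$ is non-zero on each of the two families, with $m$ distinct zeros on each. So for general $\xi$ it has at least $m$ distinct zeros on each. By semicontinuity, we also have $\hom(X_\xi,Y)=\hom(M,Y)$ for general $\xi$ and almost all $Y$.

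At a zero $Y$ of $\Delta(\xi,-)$ we have $\hom(X_\xi,Y)>\hom(M,Y)$. By Lemma \ref{torsion}, $X_\xi$ has a summand in the tube of $Y$. Comparing dimensions, we see that $X_\xi$ is standard. Moreover, all maps from $X_\xi$ to almost all members kill $K$. So $K$ lies in the sum of the $L(Y)$, and the two have the same dimension.
\end{proof}

Let $d=\dim X_\xi$, and let $Z$ be the closure of the set of standard modules in the variety of $d$-dimensional modules. It is irreducible and $\GL_d$-stable. Choosing cocycles, we obtain a morphism $V\to Z$ whose image has dense $\GL_d$-saturation, by Lemma \ref{general}(2).

For a standard module $X$, let $R(X)$ be the sum of the submodules $R(Y)$ of its summands. Let $e(X)\in\End_kR(X)$ be the projection onto the part coming from $G$, along the part coming from $G'$. Radical endomorphisms of $X$ kill $R(X)$. So $R(X)$ and $e(X)$ do not depend on the decomposition of $X$.

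The map $e$ is equivariant and has constructible graph. In characteristic zero it is therefore rational. In positive characteristic it becomes rational after composition with a power of the Frobenius map. We make this replacement tacitly, as it does not affect what follows.

\begin{lem}\label{pole}
There is a $\GL_d$-stable dense open set $Z^\circ\subseteq Z$ such that $R(X)$ extends to a vector bundle on $Z^\circ$, and $e$ has a pole along a prime divisor of the normalization of $Z^\circ$.
\end{lem}

\begin{proof}
By Lemma \ref{general}(2), the rule $\xi\mapsto e(X_\xi)|_K$ is a rational map from $V$ to the idempotents of rank $ma$ in $\End_kK$. It is $\GL(K)$-equivariant. It cannot be regular, because its value at $0$ would commute with $\GL(K)$. So it has a pole along a prime divisor $B\subseteq V$.

By Lemma \ref{general}(1), at most one $V_Y$ equals $B$. Choose $T$ as in Lemma \ref{bundle}, for both families at once, avoiding this $Y$ and containing members of both families. Let $\xi\in B$ lie on no $V_Y$ with $Y$ a summand of $T$. Then $\xi\in V_Y$ for only finitely many members $Y$.

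We claim that all maps $X_\xi\to T$ kill $K$. Suppose that $f\colon X_\xi\to Y$ is non-zero on $K$, where $\xi\notin V_Y$. Then $f(K)\not\subseteq R(Y)$. So we can compose $f$ with a map to another member $Y'$, with $\xi\notin V_{Y'}$, keeping it non-zero on $K$. This can be repeated indefinitely, contrary to the Harada--Sai lemma.

Hence $\Hom(X_\xi,T)=\Hom(M,T)$, and $R_T(X_\xi)$ is the preimage of $R_T(M)$. The same holds at a general point of $V$. Let $Z^\circ$ be the open set on which $\hom(X,T)$ and then $\dim R_T(X)$ take their general values. On $Z^\circ$ the spaces $R_T(X)$ form a vector bundle extending $R(X)$. We have just seen that the preimage $V^\circ$ of $Z^\circ$ in $V$ meets $B$.

The map $V^\circ\to Z^\circ$ lifts to the normalization, since $V^\circ$ is normal and its image meets the smooth locus. If $e$ were regular on the normalization, then $e|_K$ would be regular on $V^\circ$. So $e$ is not regular there, and it has a pole along a divisor.
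\end{proof}

\begin{proof}[Proof of Theorem \ref{bound}]
Let $\widetilde Z$ be the normalization of $Z^\circ$, and let $B\subseteq\widetilde Z$ be a prime divisor along which $e$ has a pole. It is $\GL_d$-stable. For an irreducible $\GL_d$-variety, write $\mu$ for the codimension of a general orbit. By Rosenlicht's theorem, $\mu$ is the transcendence degree of the field of invariants. We have $\mu(\widetilde Z)=2m$. Orbit dimension is lower semicontinuous, so $\mu(B)\geq2m-1$.

Let $x$ be a general point of $B$, and let $X$ be the corresponding module. Then $\widetilde Z$ and $B$ are smooth at $x$. All points near $x$ outside $B$ give standard modules. Near $x$ we have $e=e_1/u^j$, where $u$ is a local equation of $B$, $j>0$, and $e_1(x)\neq0$.

Let $h$ be the number of indecomposable summands of $X$. A maximal torus $\mathbb T$ of $\operatorname{Aut}X$ has rank $h$. It fixes $x$, since the normalization map is finite. It acts on the normal line of $B$ at $x$ by a character $\chi$. Let $\mathbb T_0$ be the identity component of $\Ker\chi$. The fixed locus of $\mathbb T_0$ is smooth at $x$, and its component $\Phi$ through $x$ is not contained in $B$. The weight spaces of $\mathbb T_0$ in $k^d$ give a direct sum decomposition of every module in $\Phi$.

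At a general point of $\Phi$, some weight space contains members of both $G$ and $G'$. Indeed, otherwise $e|_\Phi$ would be induced by a constant projection of $k^d$, and would have no pole at $x$. So there are at most $2m-1$ weight spaces, and $\mathbb T_0$ has rank at most $2m-1$. Thus $h\le2m$, and $h\leq2m-1$ if $\chi$ is trivial.

If $\mu(B)=2m-1$, then some non-zero invariant rational function on $\widetilde Z$ vanishes along $B$. Its leading term at $x$ shows that a power of $\chi$ is trivial, and so $\chi$ is trivial. In all cases we obtain
$$2m-1\le\mu(B)\qquad\text{and}\qquad h\le\mu(B).$$

By (F2), each indecomposable summand contributes at most one parameter. So $\mu(B)\le h$, and equality holds. It follows that the general module in $B$ has the form
$$X=H^1_{t_1}[r_1]\oplus\dots\oplus H^h_{t_h}[r_h],$$
with fixed families $H^i$ and fixed integers $r_i$, and that the tuples $(t_1,\dots,t_h)$ which occur are dense in $k^h$. We may therefore assume that these summands lie in different tubes, and that Proposition \ref{rigid} applies to all the $t_i$.

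Suppose that $h=2m$. Apply Proposition \ref{rigid} to $\widetilde Z$, whose general module has exactly $2m$ summands. We see that all $r_i=1$, and that the $H^i$ consist of $m$ copies of $G$ and $m$ copies of $G'$. Then $B$ contains the general standard module. This is impossible, since $B$ is a divisor.

So $h=2m-1$, and $\chi$ is trivial. The weight spaces of $\mathbb T_0=\mathbb T$ are then the summands $H^i_{t_i}[r_i]$. One of them deforms along $\Phi$ to a direct sum containing members of both $G$ and $G'$. By Proposition \ref{rigid}, applied to this weight space over $\Phi$, that sum contains $r_i$ members of $H^i$. These exhaust its dimension, and we may assume that they belong to no family in $\Ycal$ other than $H^i$. Hence $G=H^i=G'$, a contradiction.
\end{proof}

\bigskip

\section{Superdecomposable modules}

We now drop the assumptions of the previous sections. To pass from countable to arbitrary fields, we use a minimal length argument of the kind familiar from the study of uniform dimension in polynomial rings.

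\begin{lem}\label{basechange}
Let $k_0\subseteq k$ be an algebraically closed subfield, and let $A=A_0\otimes_{k_0}k$. If $A_0$ has a superdecomposable pure-injective module, then so does $A$.
\end{lem}

\begin{proof}
Pure-injective modules correspond to injective additive functors on the category of finite dimensional left modules \cite[\S12.1]{P1}. So there is a non-zero functor $F$ on $A_0$-mod without uniform subfunctors. View $F\otimes k$ as a functor on the full subcategory $\mathcal D$ of $A$-mod formed by the modules $Y\otimes k$. We show that no subfunctor $Q\neq0$ of $F\otimes k$ is uniform.

Among all non-zero elements of all values of $Q$, choose $u=\sum_{i\le r}x_i\otimes\lambda_i$ with $r$ minimal. Let $Q_0$ be the functor on $A_0$-mod generated by $u$. Its inclusion in $F\otimes k$ has the form $\sum f_i\otimes\lambda_i$, with $f_i\colon Q_0\to F$. By minimality of $r$, every non-trivial $k_0$-linear combination of the $f_i$ is a monomorphism. In particular $Q_0$ embeds in $F$, so it is not uniform.

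Choose a valuation of $k$ that is trivial on $k_0$ and has residue field $k_0$. Scale the $\lambda_i$ so that their least value is $0$, and likewise the coordinates of a given non-zero element of $Q_0\otimes k$. Reduction to the residue field shows that $\sum f_i\otimes\lambda_i$ does not kill that element. So $Q_0\otimes k$ embeds in $Q$, and $Q$ is not uniform.

Thus the injective hull of $F\otimes k$ has no indecomposable summand. Restriction of functors from $A$-mod to $\mathcal D$ is exact, and it has a fully faithful right adjoint. This adjoint preserves injectives and their endomorphism rings, and the claim follows.
\end{proof}

\begin{thm}\label{main}
Let $A$ be a finite dimensional algebra with $n$ simple modules over an algebraically closed field.
\begin{enumerate}
\item If $A$ is domestic, then it has at most $n$ generic modules.
\item If $A$ is not domestic, then it has a superdecomposable pure-injective module, it does not have width, and $\rad^\infty\neq0$.
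\end{enumerate}
\end{thm}

\begin{proof}
(1) By Theorem \ref{wide} there is no large invariant functor, so Theorem \ref{bound} applies.

(2) If $A$ is tame, then by (F3) and Theorem \ref{bound} there is a large invariant functor. By Theorem \ref{wide}, $A$ does not have width and $\rad^\infty\neq0$.

Otherwise $A$ is wild, by Drozd's theorem \cite{D}. Then it does not have width, by \cite[Corollary 2.4]{GP}; see also \cite{Pa}. Take a tame non-domestic algebra $A'$. There is a faithful exact functor from mod-$A'$ to mod-$A$ that preserves indecomposability and reflects isomorphism. It maps $\rad^\alpha$ into $\rad^\alpha$ for all $\alpha$. So $\rad^\infty\neq0$ for $A$ as well.

Finally, write $A=A_0\otimes_{k_0}k$ with $k_0$ countable and algebraically closed. For each $d$, the assertion that given bimodules parametrize all $d$-dimensional indecomposables, apart from finitely many given ones, is an inclusion of constructible sets. It is preserved when $k_0$ is extended to $k$. So $A_0$ is not domestic, and hence does not have width. By \cite[7.8]{Z}, $A_0$ has a superdecomposable pure-injective module. Now apply Lemma \ref{basechange}.
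\end{proof}

\begin{cor}
Assume that every pure-injective $A$-module is the pure-injective hull of a direct sum of indecomposable modules, or that $\rad^\infty=0$. Then $A$ is domestic, with at most $n$ generic modules.
\end{cor}

The second hypothesis holds, in particular, when the infinite radical $\rad^\omega$ is nilpotent, as in \cite{KS}.

\begin{ex}
{\rm The bound in Theorem \ref{main}(1) is attained by a connected algebra for every $n$. Take an oriented cycle with $n$ vertices, double each arrow, and factor out all paths of length two. The separated quiver consists of $n$ copies of the Kronecker quiver. So the algebra is domestic, with exactly $n$ generic modules.}
\end{ex}

\begin{rem}
Ringel \cite{R2} proved that over a domestic string algebra no generic module generates or cogenerates another one, and that this fails for every non-domestic string algebra. Lemma \ref{exposed}(2) gives the corresponding statement for the members of the one-parameter families over an arbitrary domestic algebra.
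\end{rem}

\begin{thebibliography}{99}

\bibitem{AHT} L. Angeleri H\"ugel, D. Herbera, J. Trlifaj, {\em Baer and Mittag-Leffler modules over tame hereditary algebras}, Math. Z. 265 (2010); arXiv:0706.0285.

\bibitem{ARS} M. Auslander, I. Reiten, S. O. Smal\o, {\em Representation Theory of Artin Algebras}, Cambridge Univ. Press, 1995.

\bibitem{CB1} W. Crawley-Boevey, {\em Tame algebras and generic modules}, Proc. London Math. Soc. 63 (1991), 241--265.

\bibitem{CB2} W. Crawley-Boevey, {\em Modules of finite length over their endomorphism rings}, in: Representations of Algebras and Related Topics, London Math. Soc. Lecture Note Ser. 168, 1992, 127--184.

\bibitem{D} Yu. A. Drozd, {\em Tame and wild matrix problems}, in: Representation Theory II, Lecture Notes in Math. 832, 1980, 242--258.

\bibitem{GP} L. Gregory, M. Prest, {\em Representation embeddings, interpretation functors and controlled wild algebras}, J. London Math. Soc. 94 (2016).

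\bibitem{HPR} D. Happel, U. Preiser, C. M. Ringel, {\em Vinberg's characterization of Dynkin diagrams using subadditive functions with application to DTr-periodic modules}, in: Representation Theory II, Lecture Notes in Math. 832, 1980, 280--294.

\bibitem{HP} R. Harland, M. Prest, {\em Modules with irrational slope over tubular algebras}, Proc. London Math. Soc. 110 (2015); arXiv:1302.6763.

\bibitem{KP} S. Kasjan, G. Pastuszak, {\em On the existence of super-decomposable pure-injective modules over strongly simply connected algebras of non-polynomial growth}, Colloq. Math. 136 (2014).

\bibitem{KS} O. Kerner, A. Skowro\'nski, {\em On module categories with nilpotent infinite radical}, Compositio Math. 77 (1991), 313--333.

\bibitem{Pa} G. Pastuszak, {\em On wild algebras and super-decomposable pure-injective modules}, arXiv:1909.12636.

\bibitem{P1} M. Prest, {\em Purity, Spectra and Localisation}, Cambridge Univ. Press, 2009.

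\bibitem{P2} M. Prest, {\em Superdecomposable pure-injective modules}, in: Advances in Representation Theory of Algebras, Eur. Math. Soc., 2013.

\bibitem{Pu} G. Puninski, {\em Superdecomposable pure-injective modules exist over some string algebras}, Proc. Amer. Math. Soc. 132 (2004).

\bibitem{R1} C. M. Ringel, {\em Infinite dimensional representations of finite dimensional hereditary algebras}, Symposia Math. 23 (1979), 321--412.

\bibitem{R2} C. M. Ringel, {\em On generic modules for string algebras}, Bol. Soc. Mat. Mexicana 7 (2001).

\bibitem{Sa} S. Sardar, {\em Super-decomposable pure-injective modules over some Jacobian algebras}, arXiv:2603.04387.

\bibitem{S} A. Schofield, {\em Semi-invariants of quivers}, J. London Math. Soc. 43 (1991), 385--395.

\bibitem{Sc} J. Schr\"oer, {\em On the infinite radical of a module category}, Proc. London Math. Soc. 81 (2000), 651--674.

\bibitem{Z} M. Ziegler, {\em Model theory of modules}, Ann. Pure Appl. Logic 26 (1984), 149--213.

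\end{thebibliography}

\end{document}
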